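\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{\textbf{Polynomial-time robust location and scatter estimation without symmetry or higher moments}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum covariance determinant (MCD) estimator and projection depth are affine equivariant and highly robust, but NP-hard to compute. The polynomial-time alternatives known to resist a fixed fraction of outliers in every dimension assume elliptical symmetry or algebraically certifiable bounds on higher moments. We show that anti-concentration is enough. Suppose that the distribution has a covariance matrix and that its standardized projections of all dimensions satisfy a small-ball condition, for instance a density bound $K^j$ in dimension $j$. Then a semidefinite analogue of the MCD, called \texttt{CMC}, tolerates a dimension-free fraction $\varepsilon$ of adversarial outliers among $O(p^2\log p)$ observations. It is affine equivariant, estimates the covariance within a constant factor in every direction, and estimates the mean with Mahalanobis error $O(\sqrt\varepsilon)$. Both orders are optimal. The class contains every finite-variance signal observed with a fixed share of Gaussian noise, and independent component models with skewed, discrete or heavy-tailed sources. The proof couples the data with an unobserved Gaussian sample. It gives an explicit tolerated fraction, which approaches $1/2$ near the normal model for larger polynomial sample sizes.
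\end{abstract}

\section{Introduction}

The MCD estimator (Rousseeuw, 1984) reports the mean and covariance of the subset of given size whose covariance determinant is smallest. It is usually approximated by concentration steps (Rousseeuw and Van Driessen, 1999; Hubert et al., 2012). Zhang, Song and Dai (2023) proposed using the deepest observations instead. They showed that, for elliptical distributions, projection depth and the MCD asymptotically select the same subset, and they named non-elliptical data as a direction for further work.

The underlying goal is an estimator that is affine equivariant, resists a fixed fraction of outliers, and can be computed when the dimension $p$ is large. The exact MCD and exact projection depth are NP-hard (Bernholt, 2006), and their guarantees do not automatically pass to their fast approximations. Monotone M-estimators are computable, but their breakdown point is at most of order $1/p$ (Maronna, 1976). Hardt and Moitra (2013) give evidence of a related barrier for worst-case data.

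Positive results therefore assume something about the regular observations. Diakonikolas et al.\ (2016) and Lai et al.\ (2016) treated the normal model, and Novikov (2025) treated elliptical scatter matrices. Beyond symmetry, the general tool is due to Kothari et al.\ (2018). It needs a bound on the fourth or higher moments of all projections, together with a sum-of-squares proof of that bound. Such proofs exist for sub-Gaussian laws (Diakonikolas et al., 2025) and log-concave laws (Storozhenko, 2026). For general laws with bounded kurtosis, Hopkins and Tiegel (2026) obtain relative covariance error $O(p^{1/4}\sqrt\varepsilon)$, which is informative for $\varepsilon\lesssim p^{-1/2}$.

We remove both symmetry and higher moments. Let $X\sim P$ have mean $\mu$ and covariance $\Sigma\succ0$. Put $Y=\Sigma^{-1/2}(X-\mu)$, and write $Y_E$ for the orthogonal projection of $Y$ onto a subspace $E$. It is sufficient that, for some $r>0$ and $q\in(0,1)$,
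\begin{equation}\label{sb}
\sup_{y\in E}\mathbb P\big(\|Y_E-y\|\le r\sqrt j\big)\le q^{\,j}
\quad\text{for every subspace $E$ of dimension $j\ge1$.}
\end{equation}
For $j=1$ this is the usual small-ball condition, a quantitative form of general position. Under \eqref{sb}, the proposed \emph{certified minimum covariance} (\texttt{CMC}) estimator has four properties. 1) It is affine equivariant and runs in polynomial time, with no assumption on the condition number of $\Sigma$. 2) It tolerates a fraction of adversarial outliers that depends only on $r$ and $q$. 3) Its errors have the optimal order, with $O(p^2\log p)$ observations. 4) Each output comes with a certificate that is valid whether or not the model holds.

The main idea is to couple $Y$ with a Gaussian vector that is positively correlated with it in every direction. A Gaussian sample cannot lose much variance by trimming, and this fact has a short algebraic proof. The correlation transfers the proof to the data. The algorithm never needs the Gaussian sample, because it only has to find some proof.

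Section 2 restates the MCD problem. Section 3 defines \texttt{CMC} and states the coupling theorem. Section 4 treats invariance, robustness and computation. Section 5 gives examples, and Section 6 discusses limitations. All proofs that are not given in the text are in the Supplementary Material below.

\section{MCD Estimators}

Let $x_1,\dots,x_n\in\R^p$ be the data and $z_i=(1,x_i^T)^T$. Fix $\alpha\in(1/2,1)$ and the subset size $h=\lceil\alpha n\rceil<n$. Subsets are coded by
\[
\HH=\Big\{w\in\{0,1\}^n:\sum_iw_i=h\Big\},\quad\text{with convex hull}\quad
\Omega=\Big\{\omega\in[0,1]^n:\sum_i\omega_i=h\Big\}.
\]
For $\omega\in\Omega$ define
\[
\hat\mu_\omega=\frac1h\sum_i\omega_ix_i,\qquad
\hat\Sigma_\omega=\frac1h\sum_i\omega_i(x_i-\hat\mu_\omega)(x_i-\hat\mu_\omega)^T,\qquad
M(\omega)=\frac1n\sum_i\omega_iz_iz_i^T .
\]
Since $\det M(w)=(h/n)^{p+1}\det\hat\Sigma_w$, the MCD minimizes $\det M(w)$ over $\HH$.

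A determinant can trade a large variance in one direction against slightly smaller variances in many others. To exclude this, we seek weights that are nearly minimal in every direction:
\begin{equation}\label{loew}
M(\omega)\preceq\kappa M(w)\qquad\text{for all }w\in\HH .
\end{equation}
Evaluating \eqref{loew} at the vectors $(-u^T\hat\mu_w,u^T)^T$ gives
\begin{equation}\label{cert}
\hat\Sigma_\omega+(\hat\mu_\omega-\hat\mu_w)(\hat\mu_\omega-\hat\mu_w)^T\preceq\kappa\hat\Sigma_w
\qquad\text{for all }w\in\HH .
\end{equation}
This controls the estimate by every outlier-free $h$-subset. It also shows that $(\det\hat\Sigma_\omega)^{1/p}$ is at most $\kappa$ times its value at the exact MCD. Condition \eqref{loew} is convex in $\omega$, but it has exponentially many constraints.

\section{A Semidefinite Alternative}

We require \eqref{loew} to have a short proof. For symmetric matrix-valued functions $F,F'$ on $\HH$, write $F\succeq_kF'$ if
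\[
F(w)-F'(w)=\sum_l a_l(w)a_l(w)^T\qquad\text{for all }w\in\HH,
\]
where the entries of the vectors $a_l$ are polynomials of degree at most $k$. A pair $(\kappa,\omega)$ with $\omega\in\Omega$ is \emph{feasible at level $k$} if
\begin{equation}\label{feas}
\kappa M(w)\succeq_kM(\omega).
\end{equation}
Here $w$ is the variable and $M(\omega)$ is a constant matrix. Feasibility implies \eqref{loew}, and hence $\kappa\ge1$. Finding a feasible $\omega$ is a semidefinite program.

\medskip
\noindent\textbf{Algorithm 1} (\texttt{CMC}). \emph{Input:} $x_1,\dots,x_n$, the subset size $h$ and the level $k$.
\begin{enumerate}
\item Scan the data in order to select $p+1$ affinely independent observations, and express all data in the affine coordinates they define.
\item For $\kappa=2,4,\dots,2^n$, search for $\omega\in\Omega$ satisfying \eqref{feas}, as in Proposition \ref{comp}. Stop at the first success.
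\item Return $\kappa$, and $\hat\mu_\omega,\hat\Sigma_\omega$ in the original coordinates. Report failure if Step 1 or Step 2 did not succeed.
\end{enumerate}

The question is whether \eqref{feas} can be met with $\kappa$ independent of $p$. We answer it in terms of the \emph{normal-score coefficient}
\[
\rho(P)=\max_{(Y,G)}\ \min_{\|u\|=1}\E\big[(u^TY)(u^TG)\big]\in[0,1],
\]
where the maximum is over all couplings of $Y$ with $G\sim N(0,I_p)$. This coefficient is affine invariant. For $p=1$ it is the population correlation of the normal probability plot.

In high dimension, one coupling has to serve all directions at once. The next theorem shows that anti-concentration provides such a coupling. We write $\Ent$ for differential entropy.

\begin{thm}\label{couple}
\begin{enumerate}
\item[(i)] Let $\gamma>0$. If $\Ent(Y_E)\ge j\log(\gamma\sqrt{2\pi e})$ for every subspace $E$ of dimension $j\ge1$, then $\rho(P)\ge\gamma$. In particular, if every $Y_E$ has a density bounded by $K^j$, then $\rho(P)\ge1/(K\sqrt{2\pi e})$.
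\item[(ii)] If \eqref{sb} holds, then
\[
\rho(P)\ge\frac{1-q}{1+q}\cdot\frac{r}{\sqrt{8\log\{2/(1-q)\}}}.
\]
\end{enumerate}
\end{thm}

The proof is in Section S1. It uses the triangular map of Rosenblatt (1952) and Knothe (1957), as Talagrand (1996) did for his transportation inequality, followed by a separation argument. Aras and Courtade (2022) study related Gaussian comparisons under entropy constraints. Separation is also used to obtain one coupling for all directions in the preprint arXiv:2612.43060.

The use of sum-of-squares proofs in subset indicators comes from Kothari et al.\ (2018) and Hopkins and Li (2018). Karmalkar et al.\ (2019) and Raghavendra and Yau (2020) certified anti-concentration for Gaussian and other light-tailed spherical laws, and we borrow their polynomial majorants in Section S3. Bakshi et al.\ (2024) gave quasi-polynomial certificates for light-tailed laws with nearly independent coordinates. Those certificates also cover small subsets. Ours concern large subsets, but need no tail bound, symmetry or independence.

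\section{Properties of CMC}

\subsection{Invariance}

A nonsingular affine map of the data replaces every $M(\cdot)$ by $AM(\cdot)A^T$ for one invertible matrix $A$. The set of feasible pairs is therefore unchanged. Step 1 makes the computed weights unchanged too, so the output of Algorithm 1 is exactly affine equivariant.

For given $\kappa$, the feasible weights form a compact convex set. Choosing its element of smallest norm gives a version that is also permutation invariant. The bounds below hold for every feasible choice.

\subsection{Robustness}

An \emph{$\varepsilon$-contaminated sample} is obtained from $n$ independent draws from $P$ by replacing at most $\varepsilon n$ of them arbitrarily, with full knowledge of the draws. For $0<t<1$ and $g\sim N(0,1)$, put
\[
\tau_1(t)=t+\sqrt{2t(1-t)},\qquad
\tau_\infty(t)=\E\big[g^2\,\mathbf 1\{|g|>\Phi^{-1}(1-t/2)\}\big].
\]
Thus $\tau_\infty(t)$ is the largest share of a normal variance that a fraction $t$ of the population can carry. The quantity $\tau_1(t)$ is the bound on this share that follows from four moments.

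\begin{thm}\label{main}
Fix $\alpha\in(1/2,1)$, $\varepsilon\in[0,1-\alpha)$, $\rho\in(0,1]$ and $\beta\in(0,1)$, and put $t=1-\alpha+\varepsilon$. Let either (a) $\tau=\tau_1(t)$ or (b) $\tau=\tau_\infty(t)$. Suppose that $\tau<\rho^2$, and fix $\lambda$ with
\[
0<\lambda<\lambda_*=\Big(\rho\sqrt{1-\tau}-\sqrt{(1-\rho^2)\tau}\Big)^2 .
\]
There are constants $k$ and $C$, depending only on these numbers and with $k=1$ in case (a), such that the following holds. Let $\rho(P)\ge\rho$, and let $n\ge Cp^2\log(2p)$ in case (a) or $n\ge Cp^C$ in case (b). With probability at least $1-\beta$, for every $\varepsilon$-contamination of the sample:
\begin{enumerate}
\item[(i)] no $h$ observations lie on a hyperplane, and some pair $(1/\lambda,\omega)$ is feasible at level $k$;
\item[(ii)] every feasible pair $(\kappa,\omega)$ satisfies
\[
\lambda\Sigma\preceq\hat\Sigma_\omega\preceq\frac{\kappa}{\alpha^2}\Sigma,
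\qquad
\|\Sigma^{-1/2}(\hat\mu_\omega-\mu)\|\le4\sqrt{\kappa t}.
\]
\end{enumerate}
\end{thm}

The proof occupies Sections S2--S4. Taking $1-\alpha$ slightly above $\varepsilon$ shows that level one tolerates every $\varepsilon<1/2$ with $\tau_1(2\varepsilon)<\rho(P)^2$. A higher, dimension-free level tolerates every $\varepsilon<1/2$ with $\tau_\infty(2\varepsilon)<\rho(P)^2$. The latter threshold tends to $1/2$ as $\rho(P)\to1$.

Together with Proposition \ref{comp} below, the two theorems give the result announced in the Introduction.

\begin{cor}\label{cor}
Let $P$ satisfy \eqref{sb} or the hypothesis of Theorem \ref{couple}(i), and let $\rho$ be the resulting lower bound on $\rho(P)$. Let $0<\varepsilon\le\rho^4/2500$ and $n\ge C(\rho,\varepsilon,\beta)\,p^2\log(2p)$. Run Algorithm 1 with $k=1$ and $\alpha=1-2\varepsilon$. With probability at least $1-\beta$, for every $\varepsilon$-contamination it returns estimates with
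\[
\frac{\rho^2}{2}\Sigma\preceq\hat\Sigma\preceq\frac9{\rho^2}\Sigma,
\qquad
\|\Sigma^{-1/2}(\hat\mu-\mu)\|\le\frac{20\sqrt\varepsilon}{\rho}.
\]
Under the density bound $K^j$, the function $\{1+\|\hat\Sigma^{-1/2}(x-\hat\mu)\|\}^{-1}$ also approximates the projection depth of $x$ with respect to $P$, for all $x\in\R^p$, within a factor that depends only on $K$.
\end{cor}

The orders of the errors cannot be improved. Consider $N(0,I)$ and $(1-\varepsilon)N(0,I)+\varepsilon N(e_1/\sqrt\varepsilon,I)$. Both satisfy the density bound with $K=1$, and a sample from the second becomes a sample from the first after about $\varepsilon n$ replacements. Their means differ by $\sqrt\varepsilon$, and their variances along $e_1$ differ by the factor $2-\varepsilon$.

There is also evidence that the sample size is nearly optimal for efficient methods. Even at the normal model, statistical query algorithms need the equivalent of nearly $p^2$ observations to estimate a covariance robustly in spectral norm (Diakonikolas et al., 2017).

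\subsection{Computational complexity}

At level one, \eqref{feas} is a semidefinite program with one matrix variable of order $O(np)$. The outliers may be arbitrarily large, so we ask for an exactly feasible point.

\begin{prop}\label{comp}
Fix $k$. Given rational data and a rational $\kappa$, one can, in time polynomial in the input length, either find $\omega\in\Omega$ satisfying \eqref{feas} or report failure. Failure does not occur if no $h$ observations lie on a hyperplane and some pair $(\kappa/2,\omega')$ is feasible.
\end{prop}

The proof is in Section S5. Since $M(w)\succeq_10$, feasibility persists when $\kappa$ increases. On the event of Theorem \ref{main}, Algorithm 1 therefore stops with $\kappa<4/\lambda$.

\section{Examples}

\textbf{Arbitrary signal with noise.} Let $X=W+N$, where $W$ is any finite-variance vector and $N\sim N(0,\Gamma)$ is independent of it, with $\Gamma\succeq\gamma^2\Sigma$. In coordinates with $\Sigma=I$, the choice $G=\Gamma^{-1/2}N$ gives $\E YG^T=\Gamma^{1/2}$. Hence $\rho(P)\ge\gamma$. The signal may have any dependence structure, any number of clusters and infinite third moments.

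\textbf{Independent components.} If $X$ is an invertible affine image of independent finite-variance sources, couple each source monotonically with its own normal variable. Then $\rho(P)$ is at least the smallest univariate coefficient of the sources.

\textbf{Elliptical laws.} Write $Y=RU$ with $U$ uniform on the sphere, and take $G=\chi_pU$ with an independent chi variable. Then $\rho(P)\ge\E R\,\E\chi_p/p$. This tends to one if $p\to\infty$ and $R/\sqrt p\to1$ in probability.

\textbf{Log-concave laws and their modifications.} An isotropic log-concave density on $\R^j$ is bounded by $K^j$ for an absolute constant $K$ (Klartag and Lehec, 2025), so Theorem \ref{couple}(i) applies. A bound of this form on all projections survives mixing, adding an independent vector, and reweighting by a bounded function. It also survives standardization if the covariance stays bounded, with a change of $K$.

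Table \ref{tab} evaluates the thresholds of Theorem \ref{main}. They hold in every dimension.

\begin{table}[h]
\centering
\caption{Contamination below these fractions is tolerated. Decimal thresholds are rounded down.}\label{tab}
\smallskip
\begin{tabular}{|l|c|c|c|}
\hline
Model & $\rho^2$ & Level one & Higher level\\
\hline
Normal & $1$ & $1/6$ & $1/2$\\
Uniform sources & $3/\pi$ & $0.15$ & $0.28$\\
Exponential sources & $0.815$ & $0.11$ & $0.16$\\
Symmetric binary sources & $2/\pi$ & $0.07$ & $0.09$\\
Any signal, noise covariance $\succeq\Sigma/2$ & $1/2$ & $0.04$ & $0.06$\\
\hline
\end{tabular}
\end{table}

\section{Discussion}

Two moments and anti-concentration suffice for an affine equivariant, polynomial-time estimator whose robustness does not deteriorate with the dimension. This extends provably robust computation to skewed, clustered and heavy-tailed data.

The result has three limitations. First, the tolerated fraction depends on $\rho(P)$, and we do not know whether every fraction below $1/2$ can be tolerated in polynomial time under the density bound alone. Second, we do not prove that the scatter error vanishes with $\varepsilon$ for non-normal laws. Under two moments this is impossible, and under bounded kurtosis it is not settled here. Third, the semidefinite program is far slower than concentration steps or random projections, and we report no numerical experiments. A first-order or spectral method for finding the certificate would be the natural next step.

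\section*{Supplementary Material}

\subsection*{S1. Proof of Theorem \ref{couple}}

\begin{lem}\label{ent}
Let $V\in\R^p$ have a density and finite second moments. Suppose that $\Ent(V_E)\ge j\log(\gamma\sqrt{2\pi e})$ for every subspace $E$ of dimension $j\ge1$. Then some coupling with $G\sim N(0,I_p)$ satisfies $\E[(u^TV)(u^TG)]\ge\gamma\|u\|^2$ for all $u$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of matrices $\frac12\E(VG^T+GV^T)$ over all couplings. It is convex. It is compact, because the couplings form a weakly compact set on which $\|V\|\|G\|$ is uniformly integrable. (This also shows that the maximum defining $\rho(P)$ is attained.) If $\mathcal C$ contained no matrix $\succeq\gamma I$, separation would give $A\succeq0$ with $\E V^TAG<\gamma\tr A$ for all couplings. It therefore suffices to construct, for each $A\succeq0$, a coupling with $\E V^TAG\ge\gamma\tr A$.

Use an orthonormal eigenbasis of $A$, with eigenvalues $a_1\ge\dots\ge a_p\ge a_{p+1}:=0$. Let $F_i(\cdot\mid V_{<i})$ be the conditional distribution function of $V_i$ given the earlier coordinates, and put $G_i=\Phi^{-1}(F_i(V_i\mid V_{<i}))$. Then $G\sim N(0,I_p)$.

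Given $V_{<i}$, the pair $(V_i/\gamma,G_i)$ is monotonically coupled, and so is optimal for quadratic cost. Talagrand's inequality states that $W_2^2(\nu,N(0,1))\le2\,\mathrm{KL}(\nu\,\|\,N(0,1))$. Applying it conditionally and averaging gives
\[
\E(V_i/\gamma-G_i)^2\le\E V_i^2/\gamma^2+\log(2\pi\gamma^2)-2\Ent(V_i\mid V_{<i}).
\]
All entropies here are finite, by the hypothesis and the second moments. Expanding the square,
\[
\E V_iG_i\ge\gamma\big\{1+\Ent(V_i\mid V_{<i})-\log(\gamma\sqrt{2\pi e})\big\}.
\]
By the chain rule and the hypothesis, $\sum_{i\le j}\E V_iG_i\ge\gamma j$ for every $j$. Hence
\[
\E V^TAG=\sum_{j=1}^p(a_j-a_{j+1})\sum_{i\le j}\E V_iG_i\ge\gamma\tr A.\qedhere
\]
\end{proof}

Part (i) is the case $V=Y$. A density bounded by $K^j$ has entropy at least $-j\log K$.

For part (ii), define $\sigma>0$ by $e^{-r^2/(8\sigma^2)}=(1-q)/2$. Let $V=Y+\sigma G'$ with an independent $G'\sim N(0,I_p)$. Then $\Ent(V_E)=j\log(\sigma\sqrt{2\pi e})+I_E$, where $I_E$ is the mutual information between $Y_E$ and $V_E$.

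We bound $I_E$ by the cutoff rate (Gallager, 1968). Let $f(v\mid y)$ and $f(v)$ be the conditional and marginal densities of $V_E$, and put $b(v)=\E\sqrt{f(v\mid Y_E)}$. The inequalities of Jensen and Cauchy--Schwarz give
\[
I_E=-2\E\log\sqrt{\frac{f(V_E)}{f(V_E\mid Y_E)}}\ge-2\log\int\sqrt f\,b\ge-\log\int b^2 .
\]
With $Y'$ an independent copy of $Y$, condition \eqref{sb} gives
\[
\int b^2=\E\exp\Big(-\frac{\|Y_E-Y'_E\|^2}{8\sigma^2}\Big)
\le q^j+\Big(\frac{1-q}2\Big)^j\le\Big(\frac{1+q}2\Big)^j .
\]
So Lemma \ref{ent} applies with $\gamma=2\sigma/(1+q)$. Extend its coupling by drawing $(Y,G')$ from their conditional law given $V$. For unit $u$ we have $\E[(u^TG')(u^TG)]\le1$, and thus $\E[(u^TY)(u^TG)]\ge\gamma-\sigma=\sigma(1-q)/(1+q)$. \qed

\subsection*{S2. Preliminaries for Theorem \ref{main}}

\textbf{Rules for certificates.} Scalars are treated as $1\times1$ matrices. We write $\succeq_*$ when the level is bounded independently of $n$ and $p$.
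\begin{enumerate}
\item[(R1)] The relation $F\succeq_*0$ is preserved by sums, traces, products with scalar sums of squares, and maps $F\mapsto AFA^T$ with $A$ polynomial of bounded degree. A $\{0,1\}$-valued polynomial is its own square.
\item[(R2)] If the entries of $A$ have degree at most $k$, then $AA^T\preceq_k\|A\|_F^2I$. Indeed, each column $a$ satisfies $\|a\|^2I-aa^T=\sum_{i<j}(a_ie_j-a_je_i)(a_ie_j-a_je_i)^T$.
\item[(R3)] A polynomial $\pi\ge0$ on $[0,\infty)$ has the classical representation $\sigma_0(y)+y\sigma_1(y)$, where $\sigma_0,\sigma_1$ are sums of squares and neither term has degree above $\deg\pi$. Hence $S\succeq_*0$ implies $\pi(S)\succeq_*0$. By homogenization, a binary form that is nonnegative on $[0,\infty)^2$ becomes a sum of squares when sums of squares are substituted for its arguments.
\end{enumerate}

\textbf{The good event.} By affine invariance, assume $\mu=0$ and $\Sigma=I$. Let $(X_i,G_i)$ be independent copies of an optimal coupling, where $X_1,\dots,X_n$ is the uncontaminated sample. Put $d=p+1$, $Z_i=(1,X_i^T)^T$ and $B_i=(1,G_i^T)^T$. Then
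\[
\E Z_iZ_i^T=\E B_iB_i^T=I_d,\qquad \E(Z_iB_i^T+B_iZ_i^T)\succeq2\rho I_d .
\]
We use two small constants, first $\delta$ and then $\eta$, which depend only on the parameters of the theorem. Let $\xi_i$ be the indicator that both $\|Z_i\|^2$ and $\|B_i\|^2$ are at most $d/\eta$. By Markov's inequality, $\mathbb P(\xi_i=0)\le2\eta$.

If $n\ge C(\eta,\beta)\,p^2\log(2p)$, the following hold with probability at least $1-\beta/2$:
\begin{gather}
\frac1n\sum_i\xi_i\ge1-3\eta,\qquad\Big\|\frac1n\sum_i\xi_iX_i\Big\|\le2\sqrt\eta,\label{e1}\\
\frac1n\sum_i\xi_iZ_iZ_i^T\preceq(1+\eta)I,\qquad\frac1n\sum_i\xi_iB_iB_i^T\preceq(1+\eta)I,\label{e2}\\
\frac1n\sum_i\xi_i(Z_iB_i^T+B_iZ_i^T)\succeq2(\rho-2\eta^{1/4})I,\label{e3}\\
\frac1n\sum_i\xi_i(B_i^TAB_i-\tr A)^2\le(2+\eta)\|A\|_F^2\quad\text{for all symmetric }A.\label{e4}
\end{gather}
To see this, first consider expectations. We have $\|\E\xi_iX_i\|\le\sqrt{2\eta}$ and $\E(B_i^TAB_i-\tr A)^2\le2\|A\|_F^2$. For unit $u$, the bound $\E(u^TB_i)^4\le3$ gives $|\E(1-\xi_i)(u^TZ_i)(u^TB_i)|\le(6\eta)^{1/4}$.

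Next, each average is within $\eta$ of its expectation in operator norm, by the matrix Bernstein inequality (Tropp, 2012). In \eqref{e1}--\eqref{e3} the summands have norm at most $2d/\eta$. In \eqref{e4} they are $\xi_iv_iv_i^T$ with $v_i=\mathrm{vec}(B_iB_i^T-I)$. These have norm at most $2d^2/\eta^2$, and their second moment has norm at most $4d^2/\eta^2$.

\textbf{Lost observations.} Let $O$ be the set of replaced indices. Put $s_i=1$ for $i\in O$ and $s_i=1-w_i$ otherwise. Thus $s_i=0$ exactly when observation $i$ is uncontaminated and selected by $w$. On $\HH$ we have $\sum_is_i=n-h+|O|-\sum_{i\in O}(1-w_i)$, so
\begin{equation}\label{sbar}
\bar s:=\frac1n\sum_is_i\preceq_1t .
\end{equation}

\subsection*{S3. Trimming a Gaussian sample}

Put $S=S(w)=n^{-1}\sum_i\xi_is_iB_iB_i^T$. Note that $S\succeq_10$.

\begin{lem}\label{gauss}
For each $\delta\in(0,1)$ there is $k=k(t,\delta)$, equal to one in case (a), with the following property. If $\eta$ is small enough and $n$ is as in Theorem \ref{main} with $C$ large enough, then with probability at least $1-\beta$, \eqref{e1}--\eqref{e4} hold and $S\preceq_k(\tau+5\delta)I$ for every $O$ with $|O|\le\varepsilon n$.
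\end{lem}

\begin{proof}
Let $N=n^{-1}\sum_i\xi_i(s_i-t)(B_iB_i^T-I)$. By \eqref{e1}, \eqref{e2} and \eqref{sbar},
\begin{equation}\label{SN}
S=N+\Big(\frac1n\sum_i\xi_is_i\Big)I+\frac tn\sum_i\xi_i(B_iB_i^T-I)\preceq_1N+(t+4\eta)I .
\end{equation}
By \eqref{e4} and Cauchy--Schwarz, every $a\in\R^n$ satisfies
\[
\Big\|\frac1n\sum_i\xi_ia_i(B_iB_i^T-I)\Big\|_F^2\le\frac{2+\eta}n\sum_ia_i^2 .
\]
A nonnegative quadratic form is a sum of squares. Substituting $a_i=s_i-t$ therefore gives
\begin{equation}\label{NF}
\|N\|_F^2\preceq_1\frac{2+\eta}{n}\sum_i(s_i-t)^2=(2+\eta)\{(1-2t)\bar s+t^2\}.
\end{equation}

\emph{Case (a).} The condition $\tau_1(t)<1$ forces $t<1/3$. By \eqref{sbar} and \eqref{NF}, $\|N\|_F^2\preceq_1b^2$ with $b=\sqrt{(2+\eta)t(1-t)}$. By (R2),
\[
2b(bI-N)=(bI-N)^2+(b^2-\|N\|_F^2)I+(\|N\|_F^2I-N^2)\succeq_10 .
\]
With \eqref{SN}, this proves the claim for small $\eta$.

\emph{Case (b).} Since $(s_i-t)^2\preceq_11$, \eqref{NF} and (R2) give
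\begin{equation}\label{N3}
\tr N^2\preceq_13,\qquad N^2\preceq_13I .
\end{equation}
Put $\theta=\Phi^{-1}(1-t/2)$ and $f(y)=(y^2-\theta^2)_+$, so that $\tau=\theta^2t+\E f(g)$.

\emph{Step 1: a polynomial majorant.} We first show that $\E f(u^TB_1)\le\E f(g)$ for unit $u$. The variable $u^TB_1$ has the law of $a+bg$ with $a^2+b^2=1$, and by continuity we may assume $b>0$. For $v\ge0$, the variable $(\sqrt v+bg)^2$ has the law of $b^2\chi^2_{1+2L}$, where $L$ is Poisson with mean $v/(2b^2)$. The sequence $l\mapsto\E(b^2\chi^2_{1+2l}-\theta^2)_+$ is convex, being the mean of a convex function of a random walk with nonnegative steps. Poisson averaging preserves convexity, so $v\mapsto\E f(\sqrt v+bg)$ is convex. With $g'$ an independent copy of $g$, Jensen's inequality and the evenness of $f$ give
\[
\E f(a+bg)\le\E f(|ag'|+bg)=\E f(g).
\]

By Jackson's theorem, for large $R$ there is an even polynomial $\psi$ within $\delta/3$ of the Lipschitz function $\min(y^2,\theta^2)$ on $[-R,R]$, of degree at most an even number $m\asymp R$. Let $A=\theta^2+\delta/3$. Chebyshev's growth bound gives $|\psi(y)|\le A(2y/R)^m$ for $|y|\ge R$. Hence $\varphi(y)=y^2-\psi(y)+\delta/3+A(2y/R)^m$ satisfies
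\[
f(y)\le\varphi(y)\le f(y)+2\delta/3+3A(2y/R)^m\qquad\text{for all }y .
\]
Since $\E(u^TB_1)^m\le(1+\sqrt m)^m$, we can fix $R$ so large that $\E\varphi(u^TB_1)\le\E f(g)+\delta$ for all unit $u$. The polynomial $\varphi$ depends only on $t$ and $\delta$.

\emph{Step 2: a certificate with a multiplier.} Regard $u=(u_0,u')\in\R^d$ as a variable, and define the forms $\varphi_i(u)=\|u\|^m\varphi(u^TB_i/\|u\|)$. Applying (R3) with the arguments $(u^TB_i)^2$ and $\|u\|^2$ shows that
\[
\varphi_i(u)\quad\text{and}\quad\varphi_i(u)-\|u\|^{m-2}\{(u^TB_i)^2-\theta^2\|u\|^2\}
\]
are sums of squares. Combine them with the $\{0,1\}$-valued weights $1-\xi_is_i$ and $\xi_is_i$, average over $i$, and use \eqref{sbar}. It follows that
\[
\frac1n\sum_i\varphi_i(u)+\theta^2t\|u\|^m-\|u\|^{m-2}u^TSu
\]
is a sum of squares in $(w,u)\in\HH\times\R^d$.

Next, $\E\varphi_1(u)$ is a binary form in $u_0^2$ and $\|u'\|^2$. So $(\E f(g)+\delta)\|u\|^m-\E\varphi_1(u)$ is a sum of squares, by Step 1 and (R3).

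For $2l\le m$, the tensor $\Delta_l=n^{-1}\sum_iB_i^{\otimes2l}-\E B_1^{\otimes2l}$ satisfies $\E\|\Delta_l\|_F^2\le C_md^m/n$. Moreover, $\|\Delta_l\|_F\|u\|^{2l}\pm\langle\Delta_l,u^{\otimes2l}\rangle$ is a positive semidefinite quadratic form in $u^{\otimes l}$. Thus, for $n\ge Cd^m$ and with probability at least $1-\beta/2$, the form $\delta\|u\|^m+\E\varphi_1(u)-n^{-1}\sum_i\varphi_i(u)$ is a sum of squares. This event does not involve $O$. Adding the three certificates,
\begin{equation}\label{mult}
\|u\|^{m-2}\,u^T\{(\tau+2\delta)I-S\}u\quad\text{is a sum of squares in }(w,u),
\end{equation}
of degree bounded in terms of $m$.

\emph{Step 3: removing the multiplier.} Put $c=\tau+3\delta$ and $j=m/2$. For an integer $\ell$ and a vector $\zeta\in\R^d$, substitute $u=S^\ell N\zeta$. The polynomial $y^{2\ell}(y-c)+c^{2\ell+1}$ is nonnegative on $[0,\infty)$, so (R3) gives
\[
u^T(S-cI)u+c^{2\ell+1}\|N\zeta\|^2\succeq_*0 .
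\]
Multiply by $\|u\|^{m-2}$ and add \eqref{mult}. In terms of the sums of squares $a=\delta\|u\|^2/c^{2\ell+1}$ and $b=\|N\zeta\|^2$, the result is $a^{j-1}(b-a)\succeq_*0$. Both $b^j-a^j-ja^{j-1}(b-a)$ and $1+a^j-a$ are nonnegative for $a,b\ge0$. By (R3), therefore, $a\preceq_*1+b^j$.

Average this relation over $\zeta\sim N(0,I_d)$, which amounts to averaging positive semidefinite Gram matrices. By Wick's formula, $\E_\zeta b^j$ is a sum of $(2j-1)!!$ products of traces $\tr N^{2l}$, with the indices $l$ in each product summing to $j$. By \eqref{N3} and induction, $0\preceq_*\tr N^{2l}\preceq_*3^l$. Hence $\E_\zeta b^j\preceq_*(2j-1)!!\,3^j$, and
\[
\|S^\ell N\|_F^2\preceq_*C_1c^{2\ell},
\]
where $C_1$ depends only on $m$ and $\delta$.

Take $4\eta\le\delta$. We have $N\preceq_1\delta I+N^2/(4\delta)$ and $t\le\tau$, so \eqref{SN} gives $S-cI\preceq_1N^2/(4\delta)$. Multiplying on both sides by $S^\ell$ and using (R2),
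\[
S^{2\ell}(S-cI)\preceq_*\frac{C_1c^{2\ell}}{4\delta}I .
\]
Finally, $y^{2\ell}(y-c)\ge(c+\delta)^{2\ell}(y-c-\delta)$ for $y\ge0$. By (R3),
\[
S\preceq_*\Big\{c+\delta+\frac{C_1}{4\delta}\Big(\frac c{c+\delta}\Big)^{2\ell}\Big\}I .
\]
For a large constant $\ell$ the factor in braces is at most $\tau+5\delta$. All degrees used depend only on $m$ and $\ell$.
\end{proof}

\subsection*{S4. Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\textbf{Transfer to the data.} For $v>0$ put
\[
\Lambda(v)=\frac{\rho^2v(1+v)}{v+\tau}-v
=\rho^2(1-2\tau)+\tau-(1-\rho^2)(v+\tau)-\frac{\rho^2\tau(1-\tau)}{v+\tau}.
\]
If $\rho<1$, the maximum is at $v+\tau=\rho\sqrt{\tau(1-\tau)/(1-\rho^2)}$, which exceeds $\tau$ because $\rho^2>\tau$. The maximum equals $\lambda_*$. If $\rho=1$, then $\Lambda(v)\to\lambda_*$ as $v\to\infty$. Fix $v$ with $\Lambda(v)>\lambda$, and let $c=\rho v(1+v)/(v+\tau)$.

Write $[a]=aa^T$. For $s\in\{0,1\}$ and any vectors $Z,B$, checking the two values of $s$ gives
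\begin{multline*}
(1-s)[Z]-c(ZB^T+BZ^T)+v[Z]+\frac{c^2}{1+v}[B]+\frac{c^2s}{v(1+v)}[B]\\
=\frac{1}{1+v}\big[(1-s)\{(1+v)Z-cB\}\big]+\frac1v\big[s(vZ-cB)\big].
\end{multline*}
Apply this to $(s_i,Z_i,B_i)$, multiply by $\xi_i/n$ and sum. On the event of Lemma \ref{gauss}, using \eqref{e2} and \eqref{e3},
\[
\frac1n\sum_i\xi_i(1-s_i)[Z_i]\succeq_k
\Big\{2c(\rho-2\eta^{1/4})-(1+\eta)\Big(v+\frac{c^2}{1+v}\Big)-\frac{c^2(\tau+5\delta)}{v(1+v)}\Big\}I .
\]
At $\delta=\eta=0$ the factor in braces equals $\Lambda(v)$. Choose $\delta$, and then $\eta$, so small that it is at least $\lambda(1+\eta)$.

Let $J=\{i\notin O:\xi_i=1\}$. The left side above equals $n^{-1}\sum_{i\in J}w_i[z_i]$. The remaining terms of $M(w)$ are squares, wherever the outliers are placed. Therefore
\begin{equation}\label{low}
M(w)\succeq_k\lambda(1+\eta)I .
\end{equation}

\textbf{Part (i).} By \eqref{low}, no $h$ observations lie on a hyperplane. Take $\eta$ so small that $\varepsilon+3\eta\le1-\alpha$. Then $|J|\ge h$ by \eqref{e1}. Let $w^\circ\in\HH$ be supported on $J$. By \eqref{e2}, $M(w^\circ)\preceq(1+\eta)I$. With \eqref{low}, this shows that $(1/\lambda,w^\circ)$ is feasible.

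\textbf{Part (ii).} Let $(\kappa,\omega)$ be feasible. Average \eqref{low} over a representation of $\omega$ as a convex combination of points of $\HH$, and evaluate \eqref{loew} at $w^\circ$. This gives
\[
\lambda I\preceq M(\omega)\preceq\kappa(1+\eta)I .
\]
Now $u^T\hat\Sigma_\omega u$ is $n/h$ times the minimum over $u_0$ of the quadratic form of $M(\omega)$ at $(u_0,u)$. The scatter bounds follow once $1+\eta\le1/\alpha$.

For the location, put $a_i=1-\omega_i\mathbf 1\{i\notin O\}\in[0,1]$, so that $\sum_ia_i\le tn$. Then
\[
\frac hn\hat\mu_\omega=\frac1n\sum_i\xi_iX_i-\frac1n\sum_ia_i\xi_iX_i+\frac1n\sum_{i\notin J}\omega_ix_i .
\]
The first term has norm at most $2\sqrt\eta$. By Cauchy--Schwarz in each direction and \eqref{e2}, the second has norm at most $\sqrt{t(1+\eta)}$. Since $n-|J|\le tn$ and $M(\omega)\preceq\kappa(1+\eta)I$, the third has norm at most $\sqrt{t\kappa(1+\eta)}$. As $\kappa\ge1$ and $h/n\ge\alpha>1/2$, we obtain $\|\hat\mu_\omega\|\le4\sqrt{\kappa t}$ for small $\eta$. \qed

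\medskip
\textbf{Proof of Corollary \ref{cor}.} Here $t=3\varepsilon$ and $\tau_1(t)\le3\sqrt\varepsilon<\rho^2/16$. Thus $\sqrt{\lambda_*}\ge\rho(\sqrt{15}-1)/4$, and we may take $\lambda=\rho^2/2$. Algorithm 1 stops with $\kappa<8/\rho^2$, and Theorem \ref{main}(ii) gives the displayed bounds.

Projection depth is $1/\{1+o(x)\}$, where $o(x)=\sup_{\|u\|=1}|u^Tx-\mathrm{med}(u^TX)|/\mathrm{MAD}(u^TX)$. In standardized coordinates, $|\mathrm{med}(u^TX)|\le1$ and $1/(4K)\le\mathrm{MAD}(u^TX)\le2$. Hence
\[
(1+\|x\|)/2\le1+o(x)\le(1+4K)(1+\|x\|).
\]
By the bounds just proved, $1+\|\hat\Sigma^{-1/2}(x-\hat\mu)\|$ is also comparable to $1+\|x\|$. \qed

\subsection*{S5. Proof of Proposition \ref{comp}}

The moments of the uniform law on $\HH$ are explicit rational numbers. From them, compute a maximal set of monomials of degree at most $k$ that are linearly independent on $\HH$. Collect these in a vector $b(w)$ of length $D$. Then \eqref{feas} says that
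\[
\kappa M(w)-M(\omega)=(b(w)\otimes I)^TQ\,(b(w)\otimes I)\quad\text{on }\HH,\qquad\text{for some }Q\succeq0 .
\]
A polynomial of degree at most $2k$ vanishes on $\HH$ exactly when it is orthogonal to all monomials of degree at most $2k$. So this identity is a rational linear system of polynomial size in $(\omega,Q)$. Below, $L$ denotes a sufficiently large polynomial in the input length.

The matrix $\E\,b(w)b(w)^T$ is rational and positive definite, so its eigenvalues are at least $2^{-L}$. Averaging the trace of the identity over $\HH$ gives $\tr Q\le2^{2L}$. The solution set is therefore compact, with radius $2^{O(L)}$.

Now assume the two conditions of the proposition. Each $M(w)$, $w\in\HH$, is rational and positive definite, so $M(w)\succeq2^{-L}I$. The same then holds for $M(\omega')$. Put $\omega=(1-\vartheta)\omega'+\vartheta(h/n)\mathbf 1$ with $\vartheta=2^{-3L}$. Then
\[
\kappa M(w)-M(\omega)=2\Big\{\frac\kappa2M(w)-M(\omega')\Big\}+\{2M(\omega')-M(\omega)\}\succeq_k2^{-L-1}I .
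\]
On $\HH$ we have $D=\|b(w)\|^2+\sum_l(1-b_l(w))^2$. Hence the constant matrix $I$ has a Gram matrix $\succeq D^{-1}I$. There is thus a solution with $Q\succeq2^{-O(L)}I$ and with every $\omega_i$ at distance at least $2^{-O(L)}$ from $0$ and $1$.

The solution set therefore contains a ball of radius $2^{-O(L)}$ within the affine space defined by the linear equations. Positive semidefiniteness has an exact polynomial-time separation oracle. So the ellipsoid method (Gr\"otschel et al., 1988) finds an exact solution within a known polynomial number of steps. We report failure if it has found none by then. \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item \emph{A quantitative reverse Harg\'e inequality and applications in convex geometry}. Preprint, arXiv:2612.43060.
\item Aras, E. and Courtade, T. A. (2022). Entropy inequalities and Gaussian comparisons. arXiv:2206.14182.
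\item Bakshi, A., Kothari, P. K., Rajendran, G., Tulsiani, M. and Vijayaraghavan, A. (2024). Efficient certificates of anti-concentration beyond Gaussians. arXiv:2405.15084.
\item Bernholt, T. (2006). Robust estimators are hard to compute. Technical report, Universit\"at Dortmund.
\item Diakonikolas, I., Hopkins, S. B., Pensia, A. and Tiegel, S. (2025). SoS certifiability of subgaussian distributions and its algorithmic applications. \emph{STOC}.
\item Diakonikolas, I., Kamath, G., Kane, D. M., Li, J., Moitra, A. and Stewart, A. (2016). Robust estimators in high dimensions without the computational intractability. \emph{FOCS}.
\item Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.
\item Gallager, R. G. (1968). \emph{Information Theory and Reliable Communication}. Wiley.
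\item Gr\"otschel, M., Lov\'asz, L. and Schrijver, A. (1988). \emph{Geometric Algorithms and Combinatorial Optimization}. Springer.
\item Hardt, M. and Moitra, A. (2013). Algorithms and hardness for robust subspace recovery. \emph{COLT}.
\item Hopkins, S. B. and Li, J. (2018). Mixture models, robustness, and sum of squares proofs. \emph{STOC}.
\item Hopkins, S. B. and Tiegel, S. (2026). Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
\item Hubert, M., Rousseeuw, P. J. and Verdonck, T. (2012). A deterministic algorithm for robust location and scatter. \emph{J. Comput. Graph. Statist.}, 21, 618--637.
\item Karmalkar, S., Klivans, A. R. and Kothari, P. K. (2019). List-decodable linear regression. \emph{NeurIPS}.
\item Klartag, B. and Lehec, J. (2025). Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.}, 35.
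\item Knothe, H. (1957). Contributions to the theory of convex bodies. \emph{Michigan Math. J.}, 4, 39--52.
\item Kothari, P. K., Steinhardt, J. and Steurer, D. (2018). Robust moment estimation and improved clustering via sum of squares. \emph{STOC}.
\item Lai, K. A., Rao, A. B. and Vempala, S. (2016). Agnostic estimation of mean and covariance. \emph{FOCS}.
\item Maronna, R. A. (1976). Robust M-estimators of multivariate location and scatter. \emph{Ann. Statist.}, 4, 51--67.
\item Novikov, G. (2025). Nearly optimal robust covariance and scatter matrix estimation beyond Gaussians. arXiv:2502.06564.
\item Raghavendra, P. and Yau, M. (2020). List decodable learning via sum of squares. \emph{SODA}.
\item Rosenblatt, M. (1952). Remarks on a multivariate transformation. \emph{Ann. Math. Statist.}, 23, 470--472.
\item Rousseeuw, P. J. (1984). Least median of squares regression. \emph{J. Amer. Statist. Assoc.}, 79, 871--880.
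\item Rousseeuw, P. J. and Van Driessen, K. (1999). A fast algorithm for the minimum covariance determinant estimator. \emph{Technometrics}, 41, 212--223.
\item Storozhenko, A. (2026). On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
\item Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6, 587--600.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 389--434.
\item Zhang, M., Song, Y. and Dai, W. (2023). Fast robust location and scatter estimation: a depth-based method. arXiv:2305.07813.
\end{list}

\end{document}
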